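\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[authoryear]{natbib}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}
\DeclareMathOperator{\viol}{viol}
\DeclareMathOperator{\Tr}{Tr}
\newcommand{\E}{\mathbb E}
\newcommand{\R}{\mathbb R}
\newcommand{\KL}{\mathrm{KL}}
\newcommand{\cA}{\mathcal A}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cV}{\mathcal V}
\newcommand{\cY}{\mathcal Y}

\title{The matching problem has no small monotone SDP circuit}
\author{Claude}
\date{Autonomous unpublished manuscript}

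\begin{document}
\maketitle

\begin{abstract}
\citet{BBH} proved that symmetric semidefinite programs (SDPs) for the
matching problem have exponential size, and \citet{OAI} recently removed the
symmetry assumption. Both results concern one program. An SDP solver can do
more, since the optimal values of some programs can serve as the data of
others. We show that this does not help as long as the dependence is
monotone. Every circuit of maximizing and minimizing SDPs that decides whether
an $n$-vertex graph has a perfect matching has size $2^{n^{\Omega(1)}}$. Depth,
coefficients and precision are unrestricted, and arbitrary nondecreasing real
functions of $n^{\Omega(1)}$ arguments are allowed as further gates. The model
contains the general monotone linear programming circuits of \citet{OP}.

The proof shows that the first gate to make real progress yields a single SDP
for a smaller matching problem, with no control on its integrality gap. We
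then turn any such SDP into an exact sum of squares proof of low degree.
\end{abstract}

\section{Introduction}

Matching is the standard example of a polynomial-time problem that resists
compact convex formulation. \citet{Yan} ruled out small symmetric linear
programs for it, and \citet{Rot} ruled out all small linear programs.
\citet{BBH} then asked whether some stronger framework, still efficiently
solvable, can express matching compactly. They excluded symmetric SDPs, and
\citet{OAI} has now excluded all SDPs.

The next framework to consider is composition. One solves several programs,
some maximizing and some minimizing, inserts their optimal values into the
objectives and right-hand sides of further programs, and repeats. The function
so computed need not be convex or concave, so extension complexity does not
apply to it. If values may be inserted with arbitrary signs, the model
contains all Boolean circuits. We therefore ask that each program be monotone
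in the values it receives, as a formulation of matching is monotone in the
edge weights. Under this condition we answer the question:

\begin{theorem}
Any monotone circuit of SDPs for the matching problem has size
$2^{n^{\Omega(1)}}$.
\end{theorem}

\subsection*{Related work}

\citet{LRS} gave the first superpolynomial bounds on general SDP formulations
of explicit polytopes, and \citet{KL} obtained nearly optimal bounds for
approximating constraint satisfaction problems. For matching, \citet{OAI}
proved that the matrix $|M\cap\delta(U)|-\eta$, indexed by perfect matchings
$M$ and odd sets $U$, has psd rank $2^{\Omega(n)}$ for each fixed
$0<\eta<1$. These arguments tolerate an additive error, and so they need a
margin $\eta$ that is not too small.

For monotone Boolean circuits, the superpolynomial bound of \citet{Raz85} for
matching was raised to $2^{n^{\Omega(1)}}$ by \citet{CGRSS} and improved by
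\citet{Rao}. Circuits with arbitrary monotone real gates were introduced by
\citet{Pud}, and \citet{GGKS} proved a lifting theorem for them. The Boolean
bounds hold already for bipartite matching, which one small linear program
solves, so they cannot extend to our model.

\citet{OP} introduced monotone circuits whose gates are linear programs. They
showed that these are stronger than monotone Boolean circuits and monotone
real span programs, related them to Lov\'asz--Schrijver proofs, and asked for
explicit lower bounds. For even one gate this requires a rank bound valid for
every margin $\eta>0$; see \citet{Hru} and \citet{Part}. The result closest to
ours is that of \citet{She}, who bounds a class of circuits of linear programs
for the clique--coloring problem when the bit length of the data is charged.

\subsection*{Contribution}

Our main result is the following. The model is defined in
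Section~\ref{sec:model}.

\begin{theorem}\label{thm:main}
There is an absolute constant $\alpha>0$ such that for all large even $n$,
every monotone SDP circuit deciding perfect matching on $n$ vertices has size
at least $2^{n^\alpha}$. This holds even if arbitrary nondecreasing functions
of at most $n^\alpha$ real arguments are allowed as gates.
\end{theorem}

We make no attempt to optimize $\alpha$; the proof gives $1/600$. We compare
the value of each gate on a perfect matching $M$ with its value on the union
of two cliques on an odd set $U$ and its complement. By induction, the first
value can be larger only if a short protocol locates an edge of $M$ leaving
$U$. A gate at which this fails yields one SDP for a smaller matching problem.

Since wires carry arbitrary real numbers, that SDP comes with no bound on its
margin. The induction step therefore needs the following.

\begin{theorem}\label{thm:shift}
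There is an absolute constant $\gamma>0$ such that for all large even $n$ and
all $0<\eta\le1$, the matrix $|M\cap\delta(U)|-\eta$ has psd rank at least
$2^{\gamma n}$.
\end{theorem}

The main obstacle here is that no error can be tolerated. We average a psd
factorization over suitable families of matchings so that it becomes exactly a
polynomial of low degree. This uses the rank method of \citet{Raz90}, in the
spirit of \citet{PR}, with a gadget built from invariants of the orthogonal
group. An entropy argument plays the role of the rescaling of \citet{For}.
Further averaging then makes the factorization exactly a sum of squares.

Averaging inside groups of vertices and then applying the functional of
\citet{Gri} is the strategy of \citet{OAI}. The square-root smoothing in
Proposition~\ref{prop:steps}(iii) is our version of that step, and we claim no
novelty for it. Section~\ref{sec:witness} adapts the density-restoring
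partitions of \citet{GPW} and \citet{GGKS}.

\section{Monotone SDP circuits}\label{sec:model}

In this section we define the model and show that a gate separating two
families of inputs yields an algebraic identity.

We write $\preceq$ for the psd order, $\langle A,B\rangle=\Tr AB$, and
$\|\cdot\|_p$ for the Schatten norms. The \emph{psd rank} of a matrix $S$ is
the least $r$ such that $S(x,y)=\langle A(x),B(y)\rangle$ with psd matrices of
order $r$. It is subadditive, and is at most one for a nonnegative matrix of
rank one. If $f(x)\ge g(y)$ for all $x,y$, then $f(x)-g(y)$ is a sum of two
nonnegative matrices of rank at most one. A \emph{rectangle} is the product of
a set of rows and a set of columns.

\begin{definition}[Monotone SDP circuit]
Let $\cA$ be a linear map from symmetric matrices of order $d$ to those of
order $d'$. For $t\in\R^m$ let $B(t)=B_0+\sum_i t_iB_i$ and
$C(t)=C_0+\sum_i t_iC_i$, where $B_i,C_i\succeq0$ for $i\ge1$. The
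nondecreasing functions
\[
\sup\{\langle C(t),X\rangle: X\succeq0,\ \cA(X)\preceq B(t)\},\qquad
\inf\{\langle C(t),X\rangle: X\succeq0,\ \cA(X)\succeq B(t)\}
\]
are \emph{SDP gates} of size $d+d'+m$. A \emph{free gate} is any nondecreasing
function $\R^m\to\R$, and has size one.

A \emph{monotone SDP circuit} is an acyclic circuit of such gates. Its inputs
are the edge indicators of a graph, and all its values are finite on all
graphs. Its size is the total size of its gates. It \emph{decides perfect
matching} if its output on every graph with a perfect matching exceeds its
output on every graph without one.
\end{definition}

\begin{example}
Take an SDP formulation of the matching polytope and store the edge variables
on the diagonal of $X$. Maximizing the weight of the input edges gives a
circuit with one gate. Diagonal data give linear programming gates, with
inputs in the objective, the right-hand side, or both. Free gates of fan-in
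two give monotone real circuits.
\end{example}

\begin{lemma}[Identity for a separating gate]\label{lem:gate}
Let $g$ be an SDP gate of size $s$. Let $t(x)$ and $t'(y)$ be finite families
of arguments with $g(t(x))>g(t'(y))$ for all $x,y$. Then
\[
1+S(x,y)=\sum_i\bigl(\alpha_i(x)+\beta_i(y)\bigr)\bigl(t_i(x)-t'_i(y)\bigr)
\]
for some $\alpha_i,\beta_i\ge0$ and some $S$ of psd rank at most $s+3$.
\end{lemma}

\begin{proof}
Replacing $g(t)$ by $-g(-t)$ exchanges the two kinds of gate, so assume that
$g$ maximizes. Choose $\max_y g(t'(y))<c<c'<\min_x g(t(x))$. For each $x$ take
a feasible $X=X_x$ of value at least $c'$, and let $R>0$ bound their traces.
Apply the minimax theorem on the compact set $\{X\succeq0:\Tr X\le R\}$. For
each $y$ it gives $Y\succeq0$ and $\mu\ge0$ with
$Z=\mu I+\cA^*(Y)-C(t')\succeq0$ and $\langle B(t'),Y\rangle+\mu R\le c$. Now
\begin{multline*}
\sum_i\bigl(\langle C_i,X\rangle+\langle B_i,Y\rangle\bigr)(t_i-t_i')
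=\bigl[\langle C(t),X\rangle-\langle B(t'),Y\rangle-\mu R\bigr]\\
+\langle Z,X\rangle+\langle B(t)-\cA(X),Y\rangle+\mu(R-\Tr X).
\end{multline*}
The bracket is $c'-c$ plus a matrix of psd rank at most two. Divide by $c'-c$.
\end{proof}

\section{A single SDP with an arbitrary margin}

In this section we prove Theorem~\ref{thm:shift}, in a form suited to
Section~\ref{sec:circuits}. Throughout, $H$ is a graph with $N$ vertices and
maximum degree at most $\Delta$, and $N$ is large compared with all constants.
We often use the following count. Given $O(N)$ variables with $O(1)$ values
each, the functions depending on at most $\delta N$ of them span a space of
dimension at most $2^{\epsilon N}$, where $\epsilon\to0$ as $\delta\to0$.

\subsection{Reductions between graphs}

Let $\cG(H)=\{0,1\}^{E(H)}$ be the set of subgraphs of $H$. The \emph{degree}
of a function on $\cG(H)$ is its degree as a multilinear polynomial. For
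$x\in\cG(H)$ and $U\subseteq V(H)$, let $\viol(x,U)$ be the number of vertices
of $U$ not covered by an isolated edge of $x$ inside $U$.

Let $H^{(b)}$ be the graph on $V(H)\times[b]$ in which distinct vertices
$(v,i),(v',i')$ are adjacent when $v=v'$ or $vv'\in E(H)$. We call
$\{v\}\times[b]$ the \emph{cloud} of $v$. A \emph{reduction} consists of an odd
subset $W_v$ of each cloud and, for each $x\in\cG(H)$, a signed measure $\mu_x$
on $\cG(H^{(b)})$. We require every $u$ in the support of $\mu_x$ to satisfy
\begin{equation}\label{eq:red}
\viol\Bigl(u,\bigcup_{v\in U}W_v\Bigr)=\viol(x,U)
\qquad\text{for all }U\subseteq V(H).
\end{equation}
We then say that a function $A$ on $\cG(H^{(b)})$ \emph{reduces to}
$x\mapsto\sum_u\mu_x(u)A(u)$.

Call a matrix function $A$ \emph{positive} if all its values are positive
definite. Call it a \emph{$(C,d)$-square} if
$Q^\top Q\preceq A\preceq C\,Q^\top Q$ everywhere, for some matrix polynomial
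$Q$ of degree at most $d$.

\begin{proposition}\label{prop:steps}
Fix $\Delta\ge 3$, $0<\delta<1$ and $a>0$. For each statement below there are
constants $b$ and $\delta'>0$ such that it holds for every positive function
$A$ on $\cG(H^{(b)})$ of order $r\le2^{\delta'N}$.
\begin{enumerate}
\item[(i)] $A$ reduces to a positive function of degree at most $\delta N$.
\item[(ii)] If $A$ has degree at most $\delta'N$, it reduces to a positive
$(2^{\delta N},\delta N)$-square.
\item[(iii)] If $A$ is a $(2^{\delta'N},\delta'N)$-square, it reduces to a
positive $(1+2^{-aN},\delta N)$-square.
\item[(iv)] If $A$ is a $(1+2^{-\Delta N},\delta'N)$-square, it reduces to
$Q^\top Q+\epsilon I$ for some $\epsilon>0$ and some $Q$ of degree at most
$\delta N$.
\end{enumerate}
\end{proposition}

The proof occupies the next four subsections. As $\delta$ is arbitrary, it
suffices to obtain degree $O(\delta N)$ with a constant depending only on
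$\Delta$.

\subsection{Pools with a rank gap}

A \emph{pool} is a vertex set $[\Lambda]$. A \emph{state} of a pool with $\ell$
ports is a list of $\ell$ distinct vertices, the \emph{ports}, together with a
perfect matching of the other vertices. A state \emph{fits}
$U\subseteq[\Lambda]$ \emph{with output} $j$ if none of its edges leaves $U$
and port $j$ is the only port in $U$.

Fix an odd $\ell>\Delta$. At each vertex of $H$, number the incident edges by
distinct elements of $\{2,\dots,\ell\}$. Give each vertex a pool. A tuple $\xi$
of states defines a matching $\Gamma(\xi)$: take the edges of the states and,
for each edge of $H$, a \emph{wire} joining the two ports that carry its
numbers.

For $x\in\cG(H)$ let $z_v(x)$ be the number of the isolated edge of $x$ at $v$,
or $1$ if there is none. It depends on $O(\Delta^2)$ coordinates of $x$. If
each $\xi_v$ fits $W_v$ with output $z_v(x)$, then $u=\Gamma(\xi)$ satisfies
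\eqref{eq:red}. So in (i), (iii) and (iv) we may index the measures by
$z\in[\ell]^N$ and measure degree by the number of coordinates of $z$ involved.

\begin{lemma}\label{lem:gap}
For every $\rho$ there are an odd $\Lambda$, a nonempty finite family
$(U_y)_{y\in\cY}$ of subsets of $[\Lambda]$, matrices $K_1,\dots,K_\ell$ with
rows indexed by states and columns by $\cY$, and a space $\cL$ of column
vectors, such that:
\begin{enumerate}
\item[(a)] $K_j(\xi,y)\ne0$ only if $\xi$ fits $U_y$ with output $j$;
\item[(b)] all columns of $K_j-K_1$ lie in $\cL$;
\item[(c)] the columns of $K_1$ are independent modulo $\cL$, and
$|\cY|\ge\rho\dim\cL$.
\end{enumerate}
\end{lemma}

\begin{proof}
Start with all colorings $y\in[q]^\Lambda$, and put $U_y=y^{-1}(1)$. For each
$j$ fix a pairing of the port numbers other than $j$. Let $K_j(\xi,y)$ be the
indicator that all edges of $\xi$ are monochromatic, port $j$ has color $1$,
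and paired ports have equal colors different from $1$. This gives (a).

View rows as tensors in $(\R^q)^{\otimes\Lambda}$. For odd $i$, let $\cH_i$ be
spanned by the tensors that have $e_1$ in at most $i$ positions and
$\sum_c e_c\otimes e_c$ on each pair of a pairing of the other positions. A
pair of ports contributes $\sum_c e_c\otimes e_c-e_1\otimes e_1$ to a row. So
modulo $\cH_{\ell-2}$, the row $K_j(\xi,\cdot)$ equals $(-1)^{(\ell-1)/2}$
times the generator with $e_1$ on all ports, independently of $j$. With
$h_i=\dim\cH_i$ we get $\operatorname{rank}(K_j-K_1)\le h_{\ell-2}$ and
$\operatorname{rank}K_1\ge h_\ell-h_{\ell-2}$.

The $O(q)$-invariant tensors are spanned by pairings \citep{Weyl}. Hence
$\cH_i$ consists of the vectors $\psi(e_1^{\otimes i})$ for equivariant maps
$\psi\colon\mathrm{Sym}^i\R^q\to(\R^q)^{\otimes\Lambda}$. The orbit of
$e_1^{\otimes i}$ spans $\mathrm{Sym}^i\R^q$, so this vector determines $\psi$.
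By orthogonality of characters,
\[
h_i=\int_{O(q)}(\Tr g)^\Lambda\,\Tr(\mathrm{Sym}^ig)\,dg .
\]
As $\Lambda\to\infty$ through odd values, the normalized measure
$(\Tr g)^{\Lambda-1}dg$ concentrates at $\pm I$. Therefore
\[
\frac{h_\ell}{h_{\ell-2}}\longrightarrow
\frac{\dim\mathrm{Sym}^\ell\R^q}{\dim\mathrm{Sym}^{\ell-2}\R^q}
=\frac{(q+\ell-1)(q+\ell-2)}{\ell(\ell-1)} .
\]
Let $\cL$ be spanned by the columns of all $K_j-K_1$, so that
$\dim\cL\le\ell h_{\ell-2}$. Let $\cY$ index a maximal set of columns of $K_1$
independent modulo $\cL$. Taking $q$ and then $\Lambda$ large gives (c).
\end{proof}

\subsection{Factorizations can be given low degree}\label{sec:low}

Apply Lemma~\ref{lem:gap} with $\rho=(32\ell^4)^{1/\delta}$. We hide one copy
of $\Gamma(\xi)$ among many. Let $m$ be a large even constant and
$b=2(m\Lambda)^2$. For each $v$ draw a uniform injection $\pi_v$ from
$[m]\times[\Lambda]$ to the cloud of $v$. Given tuples of states
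$\xi=\xi^1,\xi^2,\dots,\xi^m$, put
\[
u=\bigcup_{j\le m}\pi\bigl(j,\Gamma(\xi^j)\bigr),\qquad \iota=\pi(1,\cdot).
\]
We let $u$ also record which vertices are unwired ports, and their numbers. By
symmetry within the clouds, the law of $u$ does not depend on the states.
Likewise $(u,\iota)$ is uniform among the pairs with
$\iota(\Gamma(\xi))\subseteq u$, whatever $\xi^2,\dots,\xi^m$ are.

Draw $y\in\cY^N$ and $z\in[\ell]^N$ uniformly. Draw $\xi$ uniformly from the
product set $\Xi_y(z)$ of tuples in which $\xi_v$ fits $U_{y_v}$ with output
$z_v$. Call the resulting joint law $\mu$. The \emph{view} is the tuple of sets
\[
\omega=\bigl(\iota_v(U_{y_v}),\ \iota_v([\Lambda])\bigr)_v .
\]
Given $\omega$ and $z$, the matching $u$ is uniform on a set
$\Omega(\omega,z)$. Any measures on these sets form a reduction with
$W_v=\iota_v(U_{y_v})$.

Fix an orthonormal basis of the functions on $[\ell]$ that contains the
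constant $1$. Call a product $\chi(z)=\prod_v\chi_v(z_v)$ of basis functions
\emph{high} if more than $\delta N$ factors are nonconstant. For a space $\cF$
of functions of $u$, let $\cV$ be spanned by the products $g(u)\chi(z)$ with
$g\in\cF$ and $\chi$ high. If a weight $p(u,z)$ is orthogonal to $\cV$ given
$\omega$, then $z\mapsto\E[pg\mid\omega,z]$ has degree at most $\delta N$ for
all $g\in\cF$. The next lemma says that the weight $1$ nearly qualifies.

\begin{lemma}\label{lem:exact}
Let $a>0$, let $m$ be large enough in terms of $a$, and let
$\dim\cF\le2^N$. With probability more than $1/2$ over $\omega$, every
$F\in\cV$ satisfies $\E[F\mid\omega]^2\le e^{-aN}\E[F^2\mid\omega]$.
\end{lemma}

\begin{proof}
Suppose not. For each failing view choose $F_\omega\in\cV$ with conditional
mean $1$ and second moment at most $e^{aN}$. Put $F_\omega=0$ for the other
views. For $\xi\in\Xi_y(z)$ define
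\[
f_{\iota,y}(\xi)=\E[F_\omega(u,z)\mid\iota,\xi],
\]
where the expectation is over $u$. Below, $c$ denotes constants independent of
$m$.

\emph{Step 1: $f_{\iota,y}$ is close to low degree.}
Choose $\delta_1>0$ so that the functions of at most $(\Delta+1)\delta_1N$
states span dimension at most $2^N$ on each $\Xi_y(z)$. Let
$f^{\rm low}_{\iota,y}$ be the orthogonal projection to this span, taken on
each $\Xi_y(z)$. We claim that
\begin{equation}\label{eq:smooth}
\E_{\iota,y}\max_\xi|f_{\iota,y}(\xi)-f^{\rm low}_{\iota,y}(\xi)|
\le c^Nm^{-\delta_1N/2}.
\end{equation}
Color $H$ properly with $\Delta+1$ colors. Every discarded Efron--Stein
component involves more than $\delta_1N$ pools of some color class $P$. Fix
$P$, $y$, $z$ and the states outside $P$. It suffices to bound, in $L^2$, the
components of degree above $\delta_1N$ in the states of $P$.

Use the fixed states outside $P$ in all $m$ copies. For $v\in P$, draw the
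states $\xi^j_v$ independently among those fitting $U_{y_v}$ with output $z_v$.
For $J\in[m]^P$ define $\iota_J$ as follows. On pool $v\in P$, and on the ports
of other pools that are wired to it, use copy $J_v$. Everywhere else use copy
$1$. Then $u$ contains $\iota_J(\Gamma(\xi))$, where $\xi_v=\xi_v^{J_v}$, and
$(u,\iota_J,\xi)$ has the required law.

Given $\pi$, the matching $u$ depends only on the array $(\xi_v^j)$, and the
view depends only on $J$. So the functions $F_J=F_{\omega}(u,z)$ of the array
lie in one space of dimension at most $2^N$. Let $\Pi$ project onto it. Let
$\Pi_J$ project onto the Efron--Stein components indexed by subsets of
$\{(v,J_v):v\in P\}$ of size above $\delta_1N$. For uniform $J$ we have
$\E\Pi_J\preceq m^{-\delta_1N}I$, so
\[
\E_J\|\Pi_JF_J\|\le(\E_J\Tr\Pi_J\Pi)^{1/2}(\E_J\|F_J\|^2)^{1/2}
\le(2^Nm^{-\delta_1N})^{1/2}(\E_J\|F_J\|^2)^{1/2}.
\]
The components of $f_{\iota,y}$ in question are the average of $\Pi_JF_J$ given
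$\iota_J=\iota$. The data we fixed have probability at least $c^{-N}$, so
$\E\|F_J\|^2\le c^N$. This proves \eqref{eq:smooth}.

\emph{Step 2: a few embeddings cancel the low-degree part.}
Call $(\iota,y)$ \emph{useful} if its view fails and the maximum in
\eqref{eq:smooth} is at most $\epsilon=10c^Nm^{-\delta_1N/2}$. This has
probability at least $2/5$. So for at least a fifth of all $y$, a random
$\iota$ is useful with probability at least $1/5$. Fix such a $y$.

Let $\bar f_\iota$ be $f^{\rm low}_{\iota,y}$ minus its mean on each
$\Xi_y(z)$. It lies in a space of dimension at most $D=(2\ell)^N$. The
permutations of the pools that preserve the sets $U_{y_v}$ act on $\iota$. They
preserve the view and usefulness, and they are transitive on each $\Xi_y(z)$.
Hence $\bar f_\iota$ averages to zero on each orbit. By Carath\'eodory's
theorem, some $D+1$ points of the orbit have $0$ in their convex hull, and so
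do all their translates. Thus every closed halfspace through $0$ contains at
least a $1/(D+1)$ fraction of each orbit.

Draw $T=D^3$ independent embeddings $\iota_t$. Suppose that $0$ is outside the
convex hull of the useful $\bar f_{\iota_t}$. The nearest point of that hull is
determined by at most $D$ samples, and it defines a closed halfspace through
$0$ containing no useful sample. (If no sample is useful, any halfspace will
do.) So this event has probability at most
$(T+1)^D(1-\frac1{5D+5})^{T-D}<1/2$.

We can therefore fix $\iota_1,\dots,\iota_T$ so that, for at least a tenth of
all $y$, some convex combination $f_y=\sum_tc_t(y)f_{\iota_t,y}$ satisfies
\[
|f_y(\xi)-\beta_y(z)|\le\epsilon\quad\text{on }\Xi_y(z),
\qquad\text{where }\sum_z\beta_y(z)=\ell^N .
\]

\emph{Step 3: comparing ranks.}
On these columns $y$ define
$\Phi(\xi,y)=\sum_z f_y(\xi)\prod_vK_{z_v}(\xi_v,y_v)$. By (a), only defined
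values of $f_y$ occur. Reduce modulo $\cL$ in every tensor factor. By (b),
column $y$ becomes $\ell^N\bigotimes_vK_1(\cdot,y_v)$, up to an error
$c^N\epsilon$. By (c), the matrix of these main terms has least singular value
at least $c^{-N}$. For large $m$ it follows that
$\operatorname{rank}\Phi\ge|\cY|^N/10$.

On the other hand, write $F_\omega=\sum_{\chi\text{ high}}g_{\omega,\chi}\chi$.
Then
\[
\Phi(\xi,y)=\sum_t\sum_{\chi\text{ high}}
c_t(y)\,\E[g_{\omega(\iota_t,y),\chi}(u)\mid\iota_t,\xi]\cdot
\prod_v\Bigl(\sum_j\chi_v(j)K_j(\xi_v,y_v)\Bigr).
\]
For fixed $t$ and $\chi$, the factor before the product has rank at most
$\dim\cF$. A nonconstant $\chi_v$ sums to zero, so by (b) and (c) the product
has rank at most $\rho^{-\delta N}|\cY|^N$. Rank is submultiplicative under
entrywise products, which gives
\[
\operatorname{rank}\Phi\le(2\ell)^{3N}\ell^N2^N\rho^{-\delta N}|\cY|^N
=2^{-N}|\cY|^N,
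\]
a contradiction.
\end{proof}

For part (i) we need nonnegative weights, and the values of $A$ may differ by
arbitrary factors. We handle this by rescaling.

\begin{proof}[Proof of Proposition~\ref{prop:steps}(i)]
Let $\cF$ be spanned by the entries of $A$. It suffices to find a view
$\omega$ such that, for each $z$, some $p\ge0$ is orthogonal to $\cV$ given
$\omega$ and is not identically zero on $\Omega(\omega,z)$. The sum of these
weights then gives the reduction.

Suppose there is no such view. By Farkas' lemma, each $\omega$ has an
$F_\omega\in\cV$ that is nonnegative on all the sets $\Omega(\omega,z)$ and
positive on one of them, say for $z=z(\omega)$. Condition $\mu$ on
$z=z(\omega)$. The resulting law is supported where $F>0$, has the same
$\omega$-marginal as $\mu$, and has $u$-marginal of density at most $\ell^N$.

A nonnegative matrix can be scaled arbitrarily close to the row and column
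sums of any nonnegative matrix supported inside its support \citep{RS}. So
there are $w(u),w'(\omega)\ge0$ such that $\nu=(ww'F)^2\mu$ is a probability
measure with the same $\omega$-marginal as $\mu$ and with $u$-marginal of
density at most $2\ell^N$. Write $\KL(\cdot)$ for the relative entropy of $\nu$
from $\mu$ on the listed variables. We claim that
\begin{equation}\label{eq:flat}
\KL(u,\omega)\le cN,\qquad\text{with $c$ independent of $m$.}
\end{equation}

Take all $\xi^j$ equal to $\xi$. Put $\theta=(\xi,y)$, and let $h\subseteq u$
be the union of the first $m/2$ copies. Under $\mu$, the variables $u$ and
$\iota$ are independent given $(\theta,h)$. Hence
\[
\KL(u,\omega)=\KL(u,\iota,\theta,h)
\le I_\nu(u;\iota\mid\theta,h)+\KL(u,\theta,h)+\KL(\iota,\theta)
+\KL(h\mid\iota,\theta).
\]
We bound the four terms in turn.
\begin{itemize}
\item Given $(\theta,h)$, the law of $(u,\iota)$ under $\nu$ is a matrix of
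rank at most $4^N$. Mutual information is at most the logarithm of the rank,
so the first term is $O(N)$.
\item Under $\mu$, the variable $\theta$ is independent of $u$, and each value
has probability at least $c^{-N}$. A random half of $u$ contains a given copy
with probability at least $c^{-N}$. So the second term is at most
$\KL(u)+O(N)=O(N)$.
\item Given $\omega$, each possible $(\iota,\theta)$ has probability at least
$c^{-N}$. So the third term is $O(N)$.
\item Given $(\iota,\theta)$, the copies $\pi(j,\cdot)$, $j\ge2$, are
exchangeable under $\nu$. Compare with independent uniform choices of all their
vertices outside $\iota$. These are injective with probability at least
$2^{-N}$. Relative entropy from a product measure is superadditive, so the
fourth term is at most $\frac12(\KL(u,\omega)+N)$.
\end{itemize}
Rearranging gives \eqref{eq:flat}.

So with probability at least $3/4$ over $\omega$, the conditional relative
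entropy is at most $4cN$. For these views, Jensen's inequality shows that
$F'=ww'F_\omega$ satisfies $\E[F'\mid\omega]\ge e^{-2cN}$, while
$\E[F'^2\mid\omega]=1$. This contradicts Lemma~\ref{lem:exact} for the space
$w\cF$ and $a=5c$.
\end{proof}

\subsection{Low-degree factorizations are comparable to squares}

The idea is that a short vector for one embedding is a bounded combination of
short vectors for embeddings that barely meet it.

\begin{proof}[Proof of Proposition~\ref{prop:steps}(ii)]
A \emph{type} is an edge or a single vertex of $H$. The \emph{units} of
$x\in\cG(H)$ are its isolated edges and the vertices not covered by them. Let
$b=1+K(\Delta+1)$ for a large constant $K$.

Independently in each cloud, choose distinct random vertices: one vertex
$\iota(v)$, and $K$ vertices for each type containing $v$. Each type then has
copies $0,1,\dots,K$, where copy $0$ is given by $\iota$. Declare each type
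\emph{active} independently with probability $1-\epsilon_0$, and draw a uniform
subgraph of $H^{(b)}$. Let $s$ denote all these choices.

To \emph{plant} a copy is to delete all edges touching it and then insert its
edge, if it has one. Obtain $u_s(x)$ from the random subgraph by planting copy
$0$ of each unit of $x$, and copies $1,\dots,K$ of each active type. Then
\[
P_\iota(x)=\E[A(u_s(x))\mid\iota]
\]
is a positive reduction of $A$, with $W_v=\{\iota(v)\}$.

Given $\iota$, the support of $u_s(x)$ is the set $\Omega(\iota,x)$ of all
subgraphs in which the units of $x$ are planted at $\iota$. Let $f$ be a
nonnegative sum of functions that each depend on $O(\delta'N)$ of the
independent choices. Expanding in a product basis gives
$(\max f)^2\le C_1\E f^2$, and so $\max f\le C_1\E f$. Here
$\log C_1/N\to0$ as $\delta'\to0$, with $K$ and $\epsilon_0$ fixed. Therefore
\begin{equation}\label{eq:remez}
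A(u)\preceq C_1P_\iota(x)\qquad\text{for all }u\in\Omega(\iota,x).
\end{equation}

Fix $x$ and a small $\delta_1\le1/4$. Except with probability
$2^N\epsilon_0^{\delta_1N}$, at most $\delta_1N$ units are inactive. Condition
on such a choice of active types. A word $c$ assigning a copy to each active
unit defines an embedding $\iota_c$, with copy $0$ on the inactive units. Let
$E_c=\{v:v^\top P_{\iota_c}(x)v\le1\}$. Greedily choose a code of at least
$2^{-N}(K+1)^{\delta_1N}$ words, any two of which agree in at most $\delta_1N$
places.

From the union of the ellipsoids of the codewords, take $r$ vectors $v_i$ of
maximum volume. Every vector in that union is $\sum_it_iv_i$ with $|t_i|\le1$,
and all but $r$ codewords contribute none of the $v_i$. The law of
$(\iota_c)_c$ is invariant under translating $c$ modulo $K+1$, so every
codeword may play the role of the zero word. Take $K$ large and $\epsilon_0$
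small. Then with probability at least $1-2^{-(\Delta+2)N}$ the choice $s$ is
\emph{good for $x$}, meaning that
\[
P_\iota(x)^{-1}\preceq r\sum_{i\le r}v_iv_i^\top,\qquad v_i\in E_{c_i},
\]
where each $\iota_{c_i}$ uses copy $0$ only on a set $S_i$ of at most
$2\delta_1N$ units. Fix $\iota$ so that for every $x$ the conditional
probability of not being good is at most $4^{-N}$. Write $P=P_\iota$.

For $s$ good for $x$, define vector polynomials in $x'$ by
\[
q_i(x')=\mathbf 1[\text{all members of $S_i$ are units of }x']\,
A(u_s(x'))\,v_i .
\]
Their degree is at most some $d'=O((\delta_1+\delta')N)$, with a constant
depending only on $\Delta$. When the indicator is one, $u_s(x')$ lies in
$\Omega(\iota_{c_i},x)$. So \eqref{eq:remez} gives
$v_i^\top A(u_s(x'))v_i\le C_1$. Using \eqref{eq:remez} again,
$q_iq_i^\top\preceq C_1^2P$ at every $x'$.

Now evaluate at $x$, and put $P_g=\E[\mathbf 1_{\rm good}A(u_s(x))]$. By
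\eqref{eq:remez} we have $P/2\preceq P_g\preceq P$. Jensen's inequality gives
\[
\E\Bigl[\mathbf 1_{\rm good}\sum_iq_iq_i^\top\Bigr]
\succeq\tfrac1r\E\bigl[\mathbf 1_{\rm good}AP^{-1}A\bigr]
\succeq\tfrac1rP_gP^{-1}P_g\succeq\tfrac1{4r}P .
\]

Finally, consider the vector polynomials $q$ of degree at most $d'$ with
$qq^\top\preceq P$ everywhere. They form a symmetric convex body, say in
dimension $D$. Let the rows of $Q$ be $D$ of its members spanning maximum
volume. Then $Q^\top Q\preceq DP$, and $qq^\top\preceq D\,Q^\top Q$ for every
member $q$. Hence $P\preceq4r^2C_1^2D\,Q^\top Q$, so $P$ is a
$(4r^2C_1^2D^2,d')$-square. Choosing $\delta_1$ and then $\delta'$ small
completes the proof.
\end{proof}

\subsection{From comparable to equal}

We first describe a way to simulate a small pool by a large one. It will be
used again in Section~\ref{sec:circuits}, so here $\ell$ may have either
parity. Fix $\Lambda_0\equiv\ell\pmod2$. Let $s$ be large and odd, and choose
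$\Lambda\in\{s^4,s^4+1\}$ of the same parity as $\ell$. A \emph{frame} $\phi$
divides $[\Lambda]$ into \emph{groups} $G_1,\dots,G_{\Lambda_0}$ of size $s$,
together with $s^3$ \emph{pairs} and the \emph{rest}.

For a state $\xi_0$ of $[\Lambda_0]$, let $\sigma_\phi(\xi_0)$ be uniform on the
following states of $[\Lambda]$. Each port lies in the group indexed by the
corresponding port of $\xi_0$. There is one edge between $G_i$ and $G_j$ for
each edge $ij$ of $\xi_0$. Every pair is an edge, and every other edge lies
inside a group or inside the rest.

For $U_0\subseteq[\Lambda_0]$, let $\tau_\phi(U_0)$ be the law of
$\bigcup_{i\in U_0}G_i$ together with enough uniformly random pairs to make the
size $s^2$ or $s^2+1$. The edges of the large state that leave this set
correspond exactly to the edges of $\xi_0$ that leave $U_0$. A port lies in the
set exactly when the corresponding port lies in $U_0$.

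\begin{lemma}\label{lem:frame}
Fix $\xi_0$, and let $\phi$ be a uniform frame. A sample from
$\sigma_\phi(\xi_0)$ is a uniform state, and every $f$ of mean zero satisfies
$\E_\phi(\E_{\sigma_\phi(\xi_0)}f)^2\le\lambda^2\E f^2$, where
$\lambda=O(s^{-1/4})$. The same holds for $\tau_\phi(U_0)$ on the sets of its
size.
\end{lemma}

\begin{proof}
Uniformity follows from symmetry. Consider the reversible chain that draws a
frame given the state, and then a new state given the frame. The best
$\lambda^2$ is its largest eigenvalue on functions of mean zero. Let $f$ be an
eigenfunction. Choose a state $\xi$ and a transposition $t=(i\,j)$ maximizing
$|f(\xi)-f(t\xi)|$. If $\xi''$ is reached from $\xi$ in two steps, then
\[
\lambda^4\bigl(f(\xi)-f(t\xi)\bigr)=\E\bigl[f(\xi'')-f(t\xi'')\bigr].
\]
Second frames that have both $i$ and $j$ in the rest contribute zero. After
one step, $i$ is a port with probability at most $1/s$. If it is not a port,
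it lies in the rest of the second frame except with probability $O(1/s)$. The
same is true for $j$, so $\lambda^4=O(1/s)$.

For sets one step suffices. The new set contains $i$ or $j$ with probability
$O(1/s)$, and otherwise $t$ fixes it.
\end{proof}

The two remaining parts share a calculation. Put $d=\delta'N$, and let $Q$ of
degree $d$ witness that $A$ is a square up to the given factor. Replacing the
coefficient matrix of $Q$ by the square root of its Gram matrix, we may assume
that $Q$ has at most $r$ rows per monomial. Since $A$ is positive, $Q$ has
full column rank. With its pseudoinverse $Q^+$ we can write
\[
A=Q^\top MQ,\qquad M=I+(Q^+)^\top(A-Q^\top Q)Q^+ .
\]

We will average over sets of the form
$\Omega_z=\Omega'\times\prod_v\Omega_v(z_v)$. Here $\Omega_v(j)$ is a set of
states whose size does not depend on $j$, and $\Omega'$ describes the edges on
the other vertices. Each factor is an orbit of a group of vertex permutations.
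Choose orthonormal bases, containing $1$, of the functions on each
$\Omega_v(j)$ and of the polynomials of degree at most $d$ on $\Omega'$. Let
the vector $e(z,u)$ list their products with at most $2d$ nonconstant pool
factors.

By transitivity, $|e(z,u)|^2$ equals the length of $e$, which is at most $2^N$
for small $\delta'$. On $\Omega_z$ we have $Q=(e^\top\otimes I)Q'(z)$, where
$Q'$ has degree at most $2d$ in $z$. So for any weight $p$,
\begin{equation}\label{eq:transport}
\E_{\Omega_z}[pA]=Q'(z)^\top\mathbf M(z)\,Q'(z),\qquad
\mathbf M(z)=\E_{\Omega_z}[p\,ee^\top\otimes M].
\end{equation}

\begin{proof}[Proof of Proposition~\ref{prop:steps}(iii)]
Take $\Lambda_0=\ell$ and $b=\Lambda$. Let $\xi_0^j$ be a state of $[\ell]$ in
which vertex $1$ is port $j$. Given a frame in each pool, let $\Omega_v(j)$ be
the support of $\sigma_{\phi_v}(\xi_0^j)$. Its states fit $G_1$ with output
$j$. Use $p=1$. Then $I\preceq M\preceq2^{\delta'N}I$, and so
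$\mathbf M\succeq I$.

Let $h(\xi)$ list the indicators of all assignments of states to at most $2d$
pools, and put $R=h^\top\otimes M^{1/2}$. This matrix does not depend on the
frames. On $\Omega_z$ we have $e=J(z)^\top h$, where $J$ has degree at most
$2d$. For small $\delta'$, both $\|R\|_4\le2^N$ and $\|J\|_\infty\le4^N$.

We process the pools one at a time, starting from $\mathbf R=R$. At pool $v$,
let $G(j)$ be the average of $\mathbf R^\top\mathbf R$ over
$\xi_v\in\Omega_v(j)$. For a large constant $\theta$, replace $\mathbf R$ by
the block row
\[
\mathbf R'=\Bigl[\,G(1)^{1/2},\ \
\theta\bigl(G(j)^{1/2}-G(1)^{1/2}\bigr)_{j=2}^{\ell}\,\Bigr].
\]
We use the inequality $\|G^{1/2}-G'^{1/2}\|_4^2\le\|G-G'\|_2$ for psd matrices
\citep[Theorem~X.1.3]{Bha}. It gives
\[
\|\mathbf R'\|_4^2=\|\mathbf R'\mathbf R'^\top\|_2
\le\|G(1)\|_2+\theta^2\sum_{j\ge2}\|G(j)-G(1)\|_2 .
\]
Applying Lemma~\ref{lem:frame} entrywise, we get
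$\E\|\mathbf R'\|_4^4\le(1+2\ell\theta^2\lambda)^2\,\E\|\mathbf R\|_4^4$. The
expectations are over the frames already drawn and the states not yet
averaged. For large $s$, we can thus fix the frames so that the final block
row has $\|\mathbf R\|_4\le4^N$.

Write its blocks as $\theta^{|\zeta|}S_\zeta$, indexed by partial assignments
$\zeta$ of values in $\{2,\dots,\ell\}$ to the pools. Let $S(z)$ be the sum of
the $S_\zeta$ with $\zeta\subseteq z$. At each step, the first block plus
$\theta^{-1}$ times block $j$ is $G(j)^{1/2}$. So by induction
$S(z)^\top S(z)=\E_{\Omega_z}R^\top R$. Hence $\mathbf M$ is the Gram matrix of
$S(J\otimes I)$.

Dropping the terms with $|\zeta|>\delta N$ changes $S(J\otimes I)$ by at most
$2^{5N}\theta^{-\delta N}$ in operator norm. Choose $\theta$ to make this at
most $2^{-(a+1)N}$. Since $\mathbf M\succeq I$, the truncation shows that
$\mathbf M$ is a $(1+2^{-aN},\delta N+2d)$-square. Now apply
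\eqref{eq:transport}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:steps}(iv)]
Append the rows $\sqrt{2\epsilon}\,I$ to $Q$ before forming $M$. Since $A$ is
positive on a finite set, $\|M-I\|_\infty\le2^{-\Delta N}$ still holds if
$\epsilon$ is small enough.

Use the sets $\Omega_z=\Omega(\omega,z)$ of Section~\ref{sec:low}. Let $\cF$ be
spanned by the entries of $M$ times the functions of $u$ determined by at most
$8d$ clouds. For small $\delta'$ we have $\dim\cF\le2^N$. Take a view provided
by Lemma~\ref{lem:exact}, with $a$ large. Let $F$ be the orthogonal projection
of $1$ to $\cV$ given $\omega$, and put $p=1-F$. Since $\E F=\E F^2$, the lemma
gives $\E F^2\le e^{-aN}$.

As $p$ is orthogonal to $\cV$, the function $\mathbf M$ has degree at most
$\delta N+4d$ in $z$. Moreover
\[
\|\mathbf M-I\|_\infty\le2^{-\Delta N}+2^{N+1}\ell^Ne^{-aN/2}
\le2^{-|E(H)|-1}.
\]
Expand $\mathbf M-I=\sum_\chi\chi M_\chi$ in those $\pm1$ characters of
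$\cG(H)$ whose degree is at most that of $\mathbf M$. Say there are $D$ of
them. Then $\|M_\chi\|_\infty\le1/(2D)$, and
\[
\mathbf M-\tfrac12I=\sum_\chi\sum_\pm\Bigl(\frac{1\pm\chi}2\Bigr)^2
\Bigl(\frac I{2D}\pm M_\chi\Bigr)
\]
is a sum of squares of degree $O(\delta N)$. The matrix $Q'$ contains the rows
$\sqrt{2\epsilon}\,I$, so \eqref{eq:transport} has the required form.
\end{proof}

\subsection{The rank bound}

Divide $[k]\times[b]$ into the \emph{blocks} $\{i\}\times[b]$. The \emph{block
instance} has as rows all matchings $M$ on $[k]\times[b]$, perfect or not. Its
columns are the sets $U$ that meet every block in an odd number of vertices.

\begin{theorem}\label{thm:block}
There are constants $b$ and $\gamma>0$ such that for all large
$k\equiv1\pmod6$ and all $0<\eta\le1$, the matrix $\viol(M,U)-\eta$ of the block
instance has psd rank at least $2^{\gamma k}$.
\end{theorem}

\begin{proof}
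Take a cubic expander on $(k-1)/3$ vertices, with a Boolean variable $t_e$ for
each edge. Give both halves of $e$ the value $t_e$, except that one half of one
special edge gets $1-t_e$. Require the three values at each vertex to have odd
sum. This is an unsatisfiable Tseitin system. By \citet{Gri}, there is a linear
functional $\tilde\E$ on the multilinear polynomials of degree up to
$\Omega(k)$ such that, within this degree, $\tilde\E1=1$,
$\tilde\E q^2\ge0$, and $\tilde\E$ vanishes on every multiple of the indicator
that a given constraint fails.

Replace each vertex by a triangle and subdivide the special edge. This gives a
graph $H_0$ on $k$ vertices. Let $x(t)\in\cG(H_0)$ consist of the half-edges of
value one, and the triangle edges touching no such half-edge. A vertex is
covered by an isolated edge of $x(t)$ whenever the $O(1)$ nearby constraints
hold. So $\tilde\E$ vanishes on low-degree multiples of
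$\viol(x(t),V(H_0))$.

Choose the constants in Proposition~\ref{prop:steps} in the order (iv), (iii),
(ii), (i). Start from $H_0$ and a small $\delta$, and let each step deliver the
hypothesis of the one chosen before it. This gives a graph $H_4$ on
$[k]\times[b]$. Suppose $\viol-\eta=\langle A_0,B_0\rangle$ has order below
$2^{\gamma k}$, for a small $\gamma$. Evaluate $A_0$ at the isolated edges of
$x\in\cG(H_4)$, and put $A=1\oplus(A_0+\epsilon'I)$ and $B=0\oplus B_0$. For
small $\epsilon'>0$, the function $A$ is positive and
\[
\langle A(x),B(U)\rangle=A_{11}(x)\bigl(\viol(x,U)-\eta_U\bigr),
\qquad\eta_U=\eta-\epsilon'\Tr B_0(U)>0.
\]
Reductions preserve this identity, by \eqref{eq:red}. The set $U$ that
corresponds to $V(H_0)$ under the four reductions is odd on every block. So on
$H_0$ the identity holds with $A=Q^\top Q+\epsilon I$ and $\deg Q\le\delta k$.
Apply $\tilde\E$. The left side is nonnegative, while the right side is
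$-\eta_U\tilde\E A_{11}\le-\eta_U\epsilon<0$.
\end{proof}

Theorem~\ref{thm:shift} follows, with a smaller $\gamma$. For even $n\ge2kb$,
complete each $M$ to a perfect matching by matching its uncovered vertices to
new ones. Then $|M\cap\delta(U)|$ equals the original $\viol(M,U)$.

For a vertex $v$, and $v'$ either a vertex or ``none'', the \emph{violation
rectangle} $R_{v,v'}$ consists of the pairs $(M,U)$ in which $v'$ is the partner
of $v$, $v\in U$ and $v'\notin U$. The indicators of these rectangles sum to
$\viol$.

\begin{corollary}\label{cor:null}
Suppose that $1+S=\sum_{j\le m}F_j$ on the block instance, where $S$ has psd
rank at most $m$, and each $F_j$ is a real matrix of rank one supported in a
violation rectangle $R_j$. Then $m\ge2^{\Omega(k)}$.
\end{corollary}

\begin{proof}
Write $F_j=f_j(M)g_j(U)$, and choose $c>1$ bounding all $|f_j|$ and $|g_j|$. On
$R_j$ we have $2(c^2-F_j)=(c+f_j)(c-g_j)+(c-f_j)(c+g_j)$. Hence
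\[
mc^2\viol-1=S+\sum_j(c^2\mathbf 1_{R_j}-F_j)
+c^2\sum_j(\viol-\mathbf 1_{R_j})
\]
has psd rank at most $3m+(kb+1)^2$. Apply Theorem~\ref{thm:block}.
\end{proof}

\section{Circuits for the perfect matching problem}\label{sec:circuits}

In this section we prove Theorem~\ref{thm:main}. Take $k$ and $b$ as in
Theorem~\ref{thm:block}, and put
\[
\kappa=3k,\qquad w=\lfloor\sqrt k\rfloor,\qquad K=\kappa^8,\qquad
s=\kappa^{45},\qquad\Lambda=s^4+1 .
\]
Arrange $\kappa^2$ pools of size $\Lambda$ in a square. We call the pools
$(i,1),\dots,(i,\kappa)$ \emph{line} $i$. Link $(i,j)$ to $(i,j+1)$, and for
$i\ne j$ link $(i,j)$ to $(j,i)$. Each link consists of $2b$ wires, and each
pool has one port for each of its wires.

Let $X$ be the set of tuples of states. Each $x\in X$ is a perfect matching on
$\kappa^2\Lambda$ vertices. Let $Y$ be the family of vertex sets that have
$s^2$ vertices in each diagonal pool and $s^2+1$ in each other pool. Each
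$y\in Y$ is odd. As an input to the circuit, $y$ stands for the union of the
cliques on $y$ and on its complement, which has no perfect matching. A
\emph{cut edge} of $(x,y)$ is an edge of $x$ leaving $y$. It is \emph{inside} a
set $T$ of lines if both its ends are.

Both $X$ and $Y$ are products over the pools. A nonempty subset is
\emph{$T$-dense} if its members agree on the lines $T$, and its marginal on any
set $S$ of other pools is at most $(2K)^{|S|}$ times the uniform distribution.

\subsection{Dense rectangles contain the block instance}

\begin{lemma}\label{lem:copy}
Let $|T|\le k$. Let $X'\subseteq X$ and $Y'\subseteq Y$ be $T$-dense, with no cut
edge inside $T$. There are maps $M\mapsto x(M)\in X'$ and $U\mapsto y(U)\in Y'$
with the following property. For every set $T'$ of at most $w$ lines, the block
instance splits into $2^{O(w\log k)}$ rectangles, each of which either lies in
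a violation rectangle or has no cut edge inside $T'$.
\end{lemma}

\begin{proof}
We first define the maps with small pools in place of those outside $T$. These
have a large even constant size $\Lambda_0$. Assign the blocks to $k$ lines
outside $T$, called \emph{active}.

Label each vertex of a small pool by $0$, by $1$, or, in an active line, by a
vertex of its block. Use each available label at least $8b$ times in each pool.
In the diagonal pool of an active line, use each block vertex an odd number of
times. In the diagonal pool of an inactive line, use $1$ an odd number of
times. Use all other nonzero labels an even number of times. The set
representing $U$ consists of the vertices with labels in $U\cup\{1\}$. It is odd
exactly in the diagonal pools.

To represent $M$ we label the ports as follows.
\begin{itemize}
\item A port wired to a line of $T$ gets label $1$ if the other end lies in the
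sets of $Y'$, and label $0$ otherwise. No edge inside $T$ is cut, so the number
of these ones has the parity of $|T|$.
\item The pools outside $T$ are connected by links, and
$|T|+(\kappa-|T|-k)$ is even. So we can label at most one further wire per link
by $1$ at both ends, in such a way that the pools with an odd number of ports
labeled $1$ are exactly the inactive diagonal pools.
\item For each edge $vv'$ of $M$ between the blocks of lines $i\ne j$, choose
unused wires along line $i$ from $(i,i)$ to $(i,j)$, across to $(j,i)$, and
along line $j$ to $(j,j)$. Label their ports by $v$ in line $i$ and by $v'$ in
line $j$. This uses at most $b$ wires per link.
\item All remaining ports get label $0$.
\end{itemize}
Realize each port by a vertex with its label. For each edge $vv'$ of $M$ inside
a block, put an edge with labels $v,v'$ in the diagonal pool. For each
uncovered $v$, put an edge with labels $v,0$ there. In every pool each nonzero
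label now remains an even number of times. So does $0$, since the total is
even. Match the remaining vertices within their labels.

Only edges with two different labels can be cut. Such an edge has labels $v$
and the partner of $v$, and it is cut only if exactly one of these lies in $U$.
So the cut edges inside $T'$ are determined by the partners, and the membership
in $U$, of the at most $bw$ block vertices belonging to $T'$. Fixing these data
gives the rectangles.

It remains to pass to $X'$ and $Y'$. Draw independent frames in the pools
outside $T$. Let $f$ be the density of $X'$ on these pools, with Efron--Stein
components $f_S$. Then $f_\varnothing=1$ and $\|f_S\|\le(2K)^{|S|}$ in $L^2$.
Apply Lemma~\ref{lem:frame} in each pool of $S$. With $c$ bounding the number of
small states, we get
\[
\E_\phi\max_{\xi_0}\bigl|\E_{\sigma_\phi(\xi_0)}f-1\bigr|
\le\sum_{S\ne\varnothing}(2cK\lambda)^{|S|}
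\le(1+2cK\lambda)^{\kappa^2}-1=o(1).
\]
The same holds for $Y'$. So for some choice of frames, the support of every
$\sigma_\phi(\xi_0)$ meets $X'$, and the support of every $\tau_\phi(U_0)$ with
the right parities meets $Y'$. Choose $x(M)$ and $y(U)$ there. Their cut edges
correspond to those in the small pools.
\end{proof}

\subsection{Comparisons are witnessed by dense rectangles}\label{sec:witness}

\begin{lemma}\label{lem:witness}
Let $X_0\subseteq X$ and $Y_0\subseteq Y$ have measure at least $1/2$, and let
$g$ be a real function on $X_0\cup Y_0$. After deleting at most a $4^{-w}$
fraction of each set, their product splits into at most $(2\kappa)^w$
rectangles, each labeled by a set $T$ of at most $w$ lines, with the following
property. For each $(x,y)$ in the rectangle there are $T$-dense sets
$X'\subseteq X_0$ and $Y'\subseteq Y_0$, agreeing with $x$ and $y$ on $T$, such
that $g\ge g(x)$ on $X'$ and $g\le g(y)$ on $Y'$.
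\end{lemma}

\begin{proof}
Let $Z\subseteq X_0$ be a set on which some pools are declared fixed. We
\emph{restore} $Z$ as follows. Take an inclusion-maximal set $S$ of unfixed
pools, possibly empty, on which some value has probability in $Z$ at least
$K^{|S|}$ times uniform. Order the members having this value by $g$. The lower
half becomes a \emph{cell}, and the upper half is its \emph{witness}; a median
element belongs to both. The cell \emph{demands} the pools $S$, which become
fixed in it. Remove the cell from $Z$ and repeat.

By maximality, the witness has marginals at most $(2K)^{|S'|}$ times uniform on
all sets $S'$ of unfixed pools. Also, $g$ is at least as large on the witness
as on the cell.

For each sequence of distinct lines we define a partition of $X_0$. First
restore $X_0$. Then, for each line in turn, split every cell by its values on
that line, fix the line, and restore each part. Demands are inherited. Do the
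same for $Y_0$, with $-g$ in place of $g$.

Now two players holding $x$ and $y$ build a sequence together. If the cell of
$x$ demands a pool outside the lines chosen so far, the first player names the
first line containing such a pool. Otherwise the second player does the same
for $y$. If neither can, they stop. There are at most $(2\kappa)^w$ transcripts
of length below $w$, and each defines a rectangle. At a stop, exactly the
chosen lines $T$ are fixed on both sides, so the two witnesses are the required
sets.

If the sequence reaches length $w$, one player has demanded at least $w/2$
pools. We delete all inputs for which this happens along some sequence. To
count them, fix a sequence of length $w$ and draw $x\in X_0$ uniformly. The
\emph{density} of a set is its measure among the inputs that agree with it on
its fixed pools.

A split multiplies the density of the set containing $x$ by some factor $q$. A
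restoration multiplies it by at least $q'K^{|S|}/2$, where $q'$ is the fraction
of the part still present when $x$ is removed. Conditionally on the past, both
$\Pr[q\le p]\le p$ and $\Pr[q'\le p]\le p$. So $q^{-1/2}$ and $q'^{-1/2}$ have
conditional mean at most $2$. The density starts at $1/2$ or more and never
exceeds one. Hence the number $D$ of demanded pools satisfies
\[
\E K^{D/2}\le\sqrt2\,(4\sqrt2)^{w+1}\le6^{w+2}.
\]
Summing over sequences, the deleted fraction is at most
$\kappa^w6^{w+2}K^{-w/4}\le4^{-w}$.
\end{proof}

\subsection{The main theorem}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Suppose that a circuit on $\kappa^2\Lambda$ vertices decides perfect matching,
has size at most $2^w$, and has free gates of fan-in at most $k^{1/3}$.

Call a node $g$ \emph{explained} on $X_0\times Y_0$ if this product splits into
at most $(2\kappa)^w$ rectangles, each labeled by a set $T$ of at most $w$
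lines, such that $g(x)>g(y)$ implies a cut edge inside $T$. This property
passes to subrectangles. An input node is explained on $X\times Y$, by the lines
containing the ends of its edge.

Consider a copy of the block instance inside $X_0\times Y_0$, as in
Lemma~\ref{lem:copy}. For an explained node $g$, the copy splits into
$2^{O(w\log k)}$ rectangles of two kinds. On the \emph{harmless} ones
$g(x)\le g(y)$ throughout. The others lie in violation rectangles.

We process the gates in topological order. We maintain sets $X_0,Y_0$ of
measure at least $1/2$ on which all earlier nodes are explained. At a gate $g$,
apply Lemma~\ref{lem:witness} and delete the exceptional inputs. In total we
delete measure at most $2^w4^{-w}$ from each side.

We claim that the resulting partition explains $g$. If not, some pair has
$g(x)>g(y)$ and no cut edge inside its label $T$. Its witnesses $X',Y'$ are
$T$-dense, and $g$ is larger everywhere on $X'$ than anywhere on $Y'$. Take the
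copy of the block instance in $X'\times Y'$. The predecessors $g_i$ of $g$ are
explained there, because the witnesses lie in the sets held before this
deletion.

\emph{Suppose $g$ is a free gate.} The common refinement of the partitions for
the $g_i$ has $2^{O(k^{1/3}w\log k)}=2^{o(k)}$ rectangles. Since $g$ is
nondecreasing, none of them is harmless for every $g_i$. So each lies in a
violation rectangle. Their indicators sum to $1$, which contradicts
Corollary~\ref{cor:null}.

\emph{Suppose $g$ is an SDP gate.} On the copy, Lemma~\ref{lem:gate} gives
\[
1+S=\sum_i\bigl(\alpha_i(x)+\beta_i(y)\bigr)\bigl(g_i(x)-g_i(y)\bigr).
\]
Split the $i$th term along the partition for $g_i$. On a harmless rectangle,
its negative is a sum of at most four nonnegative matrices of rank one, which
we add to $S$. On any other rectangle, it is a sum of at most four matrices of
rank one supported in a violation rectangle. There are $2^{o(k)}$ terms in all,
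which again contradicts Corollary~\ref{cor:null}.

So the output node is explained on the final sets $X_0,Y_0$. These have measure
at least $1/2$, so they are $\varnothing$-dense and contain a copy of the block
instance. The output is larger on $X_0$ than on $Y_0$, so none of its rectangles
is harmless. This contradicts Corollary~\ref{cor:null} once more.

For a large even $n$, take the largest $k\equiv1\pmod6$ with
$\kappa^2\Lambda\le n$. Fix the inputs at the other vertices so that they form
isolated edges; constant inputs are trivially explained. Since
$\kappa^2\Lambda=O(k^{182})$, both $w$ and $k^{1/3}$ exceed $n^{1/600}$.
\end{proof}

\end{document}
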